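\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,url}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\Kbar}{\bar K}
\newcommand{\Obar}{\bar{\mathcal{O}}}
\newcommand{\Rbar}{\bar R}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\Aut}{\operatorname{Aut}}
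\newcommand{\End}{\operatorname{End}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Step}[2]{\par\medskip\noindent\emph{Step #1. #2.}\enspace}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}

\begin{document}

\title[Commuting $p$-adic germs in several variables]
{Commuting $p$-adic germs in several variables and the integrality of their normal forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a finite self-map of the $p$-adic open unit polydisk that fixes the origin and is defined over a finite extension of $\QQ_p$. Assume that the iterates of $f$ have simple roots, and that the reduction of some iterate has zero derivative. In every dimension we determine the structure of those $f$ that commute with an invertible map $u$ having no root of unity among its multipliers. We prove: (1) Up to isogeny, $f$ and $u$ act on an iterated torsor under $p$-divisible formal groups, and the iterated monodromy group of $f$ is a nilpotent $p$-adic Lie group. (2) If the multipliers are non-resonant, then $f$ and $u$ are endomorphisms of an integral formal group, as Lubin predicted in one variable. (3) Resonant counterexamples exist in two variables. The method also shows that, for $m$ a power of $p$, the B\"ottcher coordinate of an integral series $x^m+mx^{m+1}(\cdots)$ is integral if and only if the backward orbit of a uniformizer generates a $p$-adic Lie extension.
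\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

We start from the normal forms of Koenigs and B\"ottcher.

\begin{proposition}
\label{prop:classical}
Let $f\in xK\ps{x}$, where $K$ is a field containing $\QQ$.
\begin{enumerate}
\item If $\lambda=f'(0)$ is neither $0$ nor a root of unity, then exactly one series $L\in x+x^2K\ps{x}$ satisfies $L\circ f=\lambda L$. Hence $f$ is an endomorphism of the formal group law $L^{-1}(L(x)+L(y))$.
\item If $f=x^m+\cdots$ with $m\ge2$, then exactly one series $\Phi\in x+x^2K\ps{x}$ satisfies $\Phi\circ f=\Phi^m$.
\end{enumerate}
\end{proposition}

From now on $K$ is a finite extension of $\QQ_p$, with ring of integers $\Ocal$, uniformizer $\pi$, and residue field $\FF$. Proposition~\ref{prop:classical} presents $f$ as an endomorphism of a group over $K$. The arithmetic question is whether the group law, or the B\"ottcher coordinate $\Phi$, has coefficients in $\Ocal$. This is so for the series of Lubin and Tate~\cite{LT}. Salerno and Silverman \cite[Theorems~4 and~5]{SS} prove that it is so for $f\in x^p+px^{p+1}\ZZ_p\ps{x}$ but not for $f=x^{p^2}+p^2x^{p^2+1}$, and they propose studying non-archimedean B\"ottcher coordinates in several variables.

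Lubin~\cite{Lubin} suggested a structural cause of integrality. He conjectured that a noninvertible series over $\Ocal$ can commute with an invertible series of infinite order only if both come from a formal group. Our main result solves this problem in any number of variables, for unramified maps with inseparable reduction. Formal groups no longer suffice. They have to be supplemented by $p$-adic analogues of nilmanifolds.

Let $R=\Ocal\ps{x}$ with $x=(x_1,\ldots,x_n)$. Let $\Obar$ be the ring of integers of $\Kbar$, let $\gn$ be its maximal ideal, and let $\Dcal=\gn\times\cdots\times\gn$ be the open unit polydisk in $\Kbar^n$. A \emph{germ} is an $n$-tuple $f\in R^n$ with $f(0)=0$. We write $f^k$ for its $k$'th iterate and $Df$ for its Jacobian matrix.

\begin{definition}
A germ $f$ is \emph{admissible} if it has the following properties.
\begin{itemize}
\item[(A1)] It is \emph{finite}, i.e., $R/(f_1,\ldots,f_n)$ is a finite $\Ocal$-module.
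\item[(A2)] All roots in $\Dcal$ of all iterates of $f$ are simple.
\item[(A3)] $Df^\nu\equiv0\pmod\pi$ for some $\nu\ge1$.
\end{itemize}
\end{definition}

Every lift of Frobenius satisfies (A1) and (A3). Every topologically nilpotent isogeny from a $p$-divisible formal group to itself is admissible.

\begin{definition}
A pair of germs $(f,u)$ is \emph{triangular} if the variables fall into blocks $y_1,\ldots,y_r$ such that the $i$'th blocks of $f$ and $u$ are
\[
  \alpha_i(y_i)+_{S_i}P_i(y_1,\ldots,y_{i-1})
  \quad\text{and}\quad
  \beta_i(y_i)+_{S_i}Q_i(y_1,\ldots,y_{i-1}).
\]
Here $S_i$ is a $p$-divisible formal group over $\Ocal$, the maps $\alpha_i,\beta_i$ are endomorphisms of $S_i$, and $P_i,Q_i$ are tuples of power series over $\Ocal$.
\end{definition}

The \emph{tower} of a finite germ $f$ is the chain of rings
\[
  R_j=\Ocal\ps{t_j}\quad(j\in\ZZ),\qquad t_j=f(t_{j+1}),
\]
where each $t_j$ is an $n$-tuple of variables. Put $R_\infty=\bigcup R_j$ and $\Rbar_j=R_j\otimes_\Ocal\Obar$ for $j\le\infty$. We call the tower \emph{Galois} if $\Frac\Rbar_\infty$ is Galois over $\Frac\Rbar_0$. Its group $G_f$ is then the profinite iterated monodromy group of $f$.

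\begin{theorem}
\label{thm:main}
Let $f$ be an admissible germ in $n$ variables. Suppose that $f$ commutes with a germ $u$ that is invertible over $\Ocal$, and that no eigenvalue of $Du(0)$ is a root of unity.
\begin{enumerate}
\item There are a commuting triangular pair $(\tilde f,\tilde u)$ and a finite germ $h$ without critical points in $\Dcal$ such that
\[
  f\circ h=h\circ\tilde f\quad\text{and}\quad u\circ h=h\circ\tilde u.
\]
\item The tower of $f$ is Galois, and $G_f$ is a torsion-free nilpotent $p$-adic Lie group.
\item The germs $f$ and $u$ are endomorphisms of a $p$-divisible formal group over $\Ocal$ if and only if $G_f$ is abelian.
\end{enumerate}
\end{theorem}

No condition is placed on $p$, on the ramification of $K$, or on the degree of $f$. Commutativity of $G_f$ can often be read off from the linear terms.

\begin{corollary}
\label{cor:main}
Let $f$ and $u$ be as in Theorem~$\ref{thm:main}$.
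\begin{enumerate}
\item Let $g$ be either $f$ or $u$. Suppose that there is no relation $\lambda\lambda'=\lambda''$ among the $\QQ_p$-conjugates of the eigenvalues of $Dg(0)$, repetitions being allowed. Then $f$ and $u$ are endomorphisms of a $p$-divisible formal group over $\Ocal$. This applies if all eigenvalues of $Df(0)$ have the same absolute value.
\item In particular, a commutative formal group law over $K$, of any dimension, has coefficients in $\Ocal$ as soon as $[p]$ and $[1+p]$ have coefficients in $\Ocal$ and $[p]$ is admissible.
\item For every $a\in\Dcal$, the iterated preimages of $a$ under $f$ generate a $p$-adic Lie extension of $K(a)$.
\end{enumerate}
\end{corollary}

Non-abelian groups appear as soon as $n=2$. Let $E/K$ be an elliptic curve with good reduction, and let $x$ be a parameter on its formal group $\hat E/\Ocal$. For $m\ge1$, let $\psi_m$ be the function on $E$ with divisor $[m]^*(O)-m^2(O)$, scaled so that the series $\Psi_m(x)=\psi_m(x)x^{m^2}/[m](x)$ has constant term~$1$. Define
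\[
  F_m(x,z)=\bigl([m](x),\;(1+z)^{m^2}\Psi_m(x)-1\bigr).
\]

\begin{theorem}
\label{thm:example}
The germs $f=F_p$ and $u=F_{1+p}$ satisfy the hypotheses of Theorem~$\ref{thm:main}$. If $E$ has supersingular reduction, then $f$ is not an endomorphism of any formal group law over the integers of a finite extension of $K$.
\end{theorem}

In one variable our method also gives a converse to Corollary~\ref{cor:main}(c). No commuting germ is assumed, and superattracting germs are allowed. The result is a Galois-theoretic criterion for the integrality studied in~\cite{SS}.

\begin{theorem}
\label{thm:galois}
Let $m>1$ be a power of $p$, and let $f\in x\Ocal\ps{x}$ be a series in one variable with $f\equiv x^m\pmod\pi$. Let $\Gamma$ be the Galois group over $K$ of the field generated by all iterated preimages of $\pi$ in $\Dcal$.
\begin{enumerate}
\item If $f\in x^m+mx^{m+1}\Ocal\ps{x}$, then $\Gamma$ is a $p$-adic Lie group if and only if the B\"ottcher coordinate of $f$ lies in $\Ocal\ps{x}$.
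\item If $f'$ has no zeros in $\Dcal$, then $\Gamma$ is a $p$-adic Lie group if and only if $f$ is an endomorphism of a formal group over $\Ocal$.
\end{enumerate}
In both cases, if $\Gamma$ is not a $p$-adic Lie group, then it has a closed subgroup that is not topologically finitely generated.
\end{theorem}

For example, by~\cite[Theorem~5]{SS}, the last conclusion holds for the polynomial $x^{p^2}+p^2x^{p^2+1}$.

\begin{remark}
Theorem~\ref{thm:main}(a) has an easy converse. In a triangular pair, $f$ is admissible whenever the $\alpha_i$ are topologically nilpotent isogenies. Indeed, (A1) and (A2) can be checked block by block, and the Jacobian matrix of a high iterate is strictly block triangular modulo $\pi$.
\end{remark}

\begin{remark}
If $E$ has ordinary reduction and $p$ is odd, the sigma function of Mazur and Tate~\cite{MT} is an integral solution of $\sigma\circ[m]=\sigma^{m^2}\psi_m$. It acts as a fibered B\"ottcher coordinate and conjugates $F_m$ to an endomorphism of $\hat E\times\hat{\mathbb G}_m$. In the supersingular case the obstruction is the Weil pairing.
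\end{remark}

Section~\ref{section:earlier} discusses the literature and quotes the two main external results that we use. In Section~\ref{section:fixed} we show that $u$ has no invariant functions modulo~$\pi$. In Section~\ref{section:covers} we deduce that every unramified cover of the polydisk to which $u$ lifts is dominated by an iterate of $f$. Section~\ref{section:main} turns the center of the resulting Galois group into a formal group and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. Theorems~\ref{thm:example} and~\ref{thm:galois} are proved in Sections~\ref{section:example} and~\ref{section:galois}, and Section~\ref{section:questions} lists what remains open.

\section{Earlier and Related Work}
\label{section:earlier}

For $n=1$, a finite noninvertible germ that commutes with a germ $u$ as in Theorem~\ref{thm:main} automatically satisfies (A3) \cite[Corollary~6.2.1 and Theorem~6.3]{Lubin}. Corollary~\ref{cor:main}(a) then specializes to Lubin's conjecture for finite series with simple roots; compare \cite[p.~131]{Sarkis}. Specter~\cite{Specter} treated height one over $\ZZ_p$. Berger treated full families~\cite{Berger17}, and fields of ramification index at most $p-1$ under a condition on the multipliers~\cite{Berger19}. Debaisieux treated height one over arbitrary $K$~\cite{Deb1} and gave an integrality criterion for formal groups of height one~\cite{Deb2}. Li~\cite{Li} obtained a formal group under the extra assumption that all iterates of $f$ are Galois. All of this work is in one variable. Our concern is the case $n\ge2$, where we know of no earlier classification.

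Ingram~\cite{Ingram} used tame B\"ottcher coordinates to reduce arboreal Galois representations to Kummer theory, and the easy half of Theorem~\ref{thm:galois}(a) is the same argument. Wild B\"ottcher coordinates have been studied since~\cite{SS} by Fu and Nie~\cite{FN} and by Ren~\cite{Ren}. The fields in Theorem~\ref{thm:galois} are Galois closures of iterate extensions in the sense of Cais and Davis~\cite{CD}. Berger~\cite{Berger16} studied the iterate extensions that are themselves Galois.

Theorem~\ref{thm:main} parallels the theory of expanding maps of compact manifolds. These are topologically conjugate to endomorphisms of infra-nilmanifolds by work of Shub, Franks and Gromov~\cite{Gromov}, and Spatzier and Yang~\cite{SY} showed that commuting maps of higher rank make the conjugacy smooth. Iterated torsors under $p$-divisible groups occur in Mumford's biextensions, in Moonen's cascades~\cite{Moonen}, and in the Tate-linear formal varieties of Chai and Oort.

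Several ideas below have antecedents. The ring $R_\infty$ and its perfect reduction are used in~\cite{Berger17,Specter}. Extracting identities from iterates close to the identity is the method of Chai~\cite{Chai}. Schematic closures of Galois submodules go back to Tate~\cite{Tate67}. Van Limbeek~\cite{vL} studied self-covers of manifolds through self-embeddings of profinite groups.

We use the following two theorems.

\begin{theorem}[Zariski--Nagata {\cite[X.3.1]{SGA1}}]
\label{thm:purity}
Let $A$ be a regular local ring, and let $C\supset A$ be a normal domain that is finite over $A$. If $C$ is unramified over every height one prime of $A$, then $C$ is \'etale over $A$.
\end{theorem}

If $A=\Ocal\ps{x}$, it follows that $C=\Ocal'\ps{x}$ with $\Ocal'$ unramified over $\Ocal$.

\begin{theorem}[Gl\"ockner--Willis \cite{GW}]
\label{thm:GW}
Let $\Gcal$ be a locally compact group with an open pro-$p$ subgroup. If $\Gcal$ has a topological automorphism $\alpha$ such that $\alpha^k(g)\to1$ for every $g\in\Gcal$, then $\Gcal$ is nilpotent.
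\end{theorem}

\section{Fixed points of the invertible germ}
\label{section:fixed}

In this section $f$ and $u$ are as in Theorem~\ref{thm:main}. The hypotheses persist if we enlarge $K$ or replace $u$ by an iterate. We write $g^*r=r\circ g$, and $\gm$ for the maximal ideal of $R$. Recall that the maximal ideals of $R[1/p]$ are the kernels of evaluation at the points of $\Dcal$.

A finite extension of regular local rings is flat, so $R$ is free over $f^*R$, say of rank $d$. Hence $A_k:=R/(f^k)$ is free of rank $d^k$ over $\Ocal$. By (A2), it is a ring of functions on the set $\Lambda_k$ of the $d^k$ roots of $f^k$. By (A3),
\begin{equation}
\label{eqn:frob}
  \text{every element of $(f^\nu)^*R$ has the form $r^p+\pi r'$ with $r,r'\in R$.}
\end{equation}
The components of $f^\nu$ lie in $\gm\cdot(x)$. So $f^k\to0$, both $\gm$-adically and at each point of $\Dcal$, and $d>1$.

Let $I_N\subset R$ be the ideal generated by the components $\delta_1,\ldots,\delta_n$ of $u^N(x)-x$. Taylor's formula gives
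\begin{equation}
\label{eqn:taylor}
  (u^N)^*r\equiv r+\sum\delta_i\,\partial_ir\pmod{I_N^2}
  \quad\text{for all $r\in R$.}
\end{equation}
Each ring $R/\gm^s$ is finite, so $I_N\subset\gm^s$ once $N$ is sufficiently divisible.

\begin{lemma}
\label{lemma:fixed}
The sequence $\pi,\delta_1,\ldots,\delta_n$ is regular, and $(R/I_N)[1/p]$ is a quotient of $A_k[1/p]$ for some $k\ge1$.
\end{lemma}
\begin{proof}
We may take $N=1$ and write $I=I_1$. Since $f$ and $u$ commute,
\begin{equation}
\label{eqn:pullback}
  (f^k)^*\delta_i=u^*f^k_i-f^k_i\in I.
\end{equation}
Write $\delta=Mx$ for a matrix $M$ over $R$, and let $s=\det M$. Then $sx_i\in I$, and $s(0)=\det(Du(0)-1)\ne0$. By~\eqref{eqn:pullback} we get $(s\circ f^k)f^k_i\in I$. At any given point of $\Dcal$, the function $s\circ f^k$ is nonzero for large $k$. So the decreasing sequence of ideals $(f^k)$ of the noetherian ring $(R/I)[1/p]$ eventually vanishes locally at each maximal ideal, and hence eventually vanishes. This proves the second assertion, and gives $k$ and $\ell$ with
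\begin{equation}
\label{eqn:generic}
  \pi^\ell f^k_i\in I\quad\text{for all $i$.}
\end{equation}

Let $\gq$ be a prime containing $I$ and $\pi$. Induction on $j$, using~\eqref{eqn:frob}, shows that $u^*r-r\in\gq^{j+1}$ for all $r\in(f^{\nu j})^*R$. Thus $(f^{\nu\ell})^*I\subset\gq^{\ell+1}$ by~\eqref{eqn:pullback}, and~\eqref{eqn:generic} gives $\pi^\ell f_i^{k+\nu\ell}\in\gq^{\ell+1}$. But $\pi$ belongs to a regular system of parameters of $R_\gq$, so $\pi^\ell\notin\gq^{\ell+1}R_\gq$. Hence $f_i^{k+\nu\ell}\in\gq$ for all $i$, and (A1) forces $\gq=\gm$. So $\pi,\delta_1,\ldots,\delta_n$ is a system of parameters of the regular ring $R$.
\end{proof}

\begin{lemma}
\label{lemma:ergodic}
\leavevmode
\begin{enumerate}
\item An element of $\EE:=\Frac\FF\ps{x}$ that is fixed by an iterate of $u$ lies in $\FF$.
\item The germ $f$ has no critical points in $\Dcal$. Equivalently, $R[1/p]$ is \'etale over $f^*R[1/p]$.
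\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lemma:fixed}, the $\delta_i$ form a basis of $I_N/I_N^2$ over $R/I_N$. The same is true for the image of $I_N$ in $\FF\ps{x}$.

(a) Suppose that $a/b\notin\FF$ is fixed by $u^N$, where $a,b\in\FF\ps{x}$. After extracting $p$'th roots, we may assume that $a/b$ is not a $p$'th power. Applying~\eqref{eqn:taylor} to $b\cdot(u^N)^*a=a\cdot(u^N)^*b$ yields
\[
  \sum(b\,\partial_ia-a\,\partial_ib)\,\delta_i\in I_N^2\,\FF\ps{x}.
\]
So $b\,\partial_ia-a\,\partial_ib\in I_N\FF\ps{x}$. This also holds for all multiples of $N$, so all partial derivatives of $a/b$ vanish. Then $a/b$ is a $p$'th power, a contradiction.

(b) Let $J=\det Df$. The chain rule gives $(u^N)^*J=wJ$ with $w\in R^*$, so $(w-1)J\in I_N$. Lemma~\ref{lemma:fixed} and (A2) show that $J$ is not a zero divisor in $R/I_N$. Hence $w-1=\sum c_i\delta_i$ with $c_i\in R$. Now~\eqref{eqn:taylor} gives $\sum(\partial_iJ-c_iJ)\delta_i\in I_N^2$, so $\partial_iJ\in JR+I_N$. Letting $N$ vary, we get $\partial_iJ\in JR$. Thus at a zero of $J$ in $\Dcal$, all derivatives of $J$ of all orders would vanish. Since $J\ne0$, there is no such zero.
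\end{proof}

\begin{lemma}
\label{lemma:lattice}
Let $M\subset R[1/p]^s$ be a free $R$-module with $M[1/p]=R[1/p]^s$. If $M$ is stable under the coordinatewise action of an iterate of $u$, then $M=R\otimes_\Ocal A$ for some lattice $A\subset K^s$.
\end{lemma}
\begin{proof}
Let $V$ be the localization of $R$ at $\pi R$. Choose a lattice $A$ with $VM\subset V\otimes A$ such that the quotient has minimal length. The image of $VM$ in $\EE\otimes A$ is a subspace stable under an iterate of $u$. Its reduced echelon basis is fixed, so by Lemma~\ref{lemma:ergodic}(a) the subspace has the form $\EE\otimes(A'/\pi A)$ with $\pi A\subset A'\subset A$. Then $VM\subset V\otimes A'$, so $A'=A$ by minimality, and Nakayama's lemma gives $VM=V\otimes A$. Finally, $M$ is free and $R=V\cap R[1/p]$, so $M=VM\cap M[1/p]=R\otimes A$.
\end{proof}

\section{Covers of the polydisk}
\label{section:covers}

The rule $t_j\mapsto u(t_j)$ defines an automorphism $U$ of $R_\infty$ that preserves every $R_j$. The next result is the key step of the paper.

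\begin{proposition}
\label{prop:covers}
Let $f$ and $u$ be as in Theorem~$\ref{thm:main}$. Let $B$ be a finite \'etale $R_0[1/p]$-algebra such that a power of $U$ extends from $R_0$ to an automorphism of $B$. Then for some $c$, the algebra $B\otimes_{R_0}\Rbar_c$ is a product of copies of $\Rbar_c[1/p]$.
\end{proposition}
\begin{proof}
The localization of $R_\infty$ at $\pi R_\infty$ is a discrete valuation ring with uniformizer $\pi$. Its residue field is algebraic over $\EE=\Frac(R_0/\pi)$, and it is perfect by~\eqref{eqn:frob}. Let $W$ be the completion of its strict henselization. The residue field $\kappa$ of $W$ is an algebraic closure of $\EE$.

We extend $U$ to $W$. A suitable power $\sigma$ extends further to an automorphism of $B\otimes_{R_0}W$ that preserves each field factor. Every element of $\kappa$ fixed by $\sigma$ lies in $\bar\FF$, since Lemma~\ref{lemma:ergodic}(a) applies to the coefficients of its minimal polynomial over $\EE$.

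Let $M$ be one of the field factors. It is totally ramified over $W[1/p]$, say of degree $e$. We claim that $M$ is generated over $W[1/p]$ by an element algebraic over $K$. We may assume that $e\ge2$.

In characteristic $0$ the discriminants of Eisenstein polynomials of degree $e$ have bounded valuation. So by Krasner's lemma there is an $s\ge2$ such that the field defined by such a polynomial depends only on its coefficients modulo $\pi^s$. Each element of $W/\pi^s$ has a unique Teichm\"uller expansion $\sum_{i<s}[c_i]\pi^i$ with digits $c_i\in\kappa$. The ring operations are given by polynomials in $p$-power roots of the digits, and $\sigma$ acts digit by digit.

Let $Y\subset\kappa^{es}$ be the set of digit vectors of the Eisenstein polynomials of degree $e$ that have a root in $M$. Then $\sigma(Y)=Y$. If $\varpi$ is one uniformizer of $M$, these polynomials are the characteristic polynomials of the elements $\sum_{i<e}w_i\varpi^i$ with $w_i\in W$, $w_0\in\pi W$ and $w_1\in W^*$. By Chevalley's theorem, $Y$ is therefore a nonempty constructible set. The ideal of its Zariski closure $\bar Y$ is $\sigma$-stable, so the reduced Gr\"obner basis of this ideal is fixed by $\sigma$. Hence $\bar Y$ is defined over $\bar\FF$, and its $\bar\FF$-points are dense. Since $Y$ contains a dense open subset of $\bar Y$, it has a point with coordinates in $\bar\FF$. That point gives a polynomial defining $M$ whose coefficients are algebraic over $K$. This proves the claim.

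After replacing $K$ by a finite Galois extension, we may thus assume that $B$ splits over $W[1/p]$. Finite extensions of a henselian discretely valued field of characteristic $0$ correspond to those of its completion, and strict henselization commutes with direct limits. So for some $c$, the algebra $B$ splits over the fraction field of the strict henselization of $R_c$ at $\pi R_c$. In other words, the normalization of $R_c$ in $B\otimes_{R_0}R_c$ is unramified over $\pi R_c$. It is unramified over all other height one primes because $B$ is \'etale. By Theorem~\ref{thm:purity}, it splits after an unramified extension of $K$.
\end{proof}

By Lemma~\ref{lemma:ergodic}(b), we may take $B=R_k[1/p]$ for any $k\ge0$. Hence the tower of $f$ is Galois.

We now set up notation for any admissible germ $f$ that has no critical points and whose tower is Galois. Let $G_j=\Aut(\Rbar_\infty/\Rbar_j)$. Since $\Rbar_\infty$ is the integral closure of $\Rbar_j$ in $\Frac\Rbar_\infty$, this is the Galois group of the corresponding field extension. The union
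\[
  \Gcal=\bigcup_{j\in\ZZ}G_j
\]
is a locally compact group in which the $G_j$ form a basis of compact open subgroups, and $G_0=G_f$.

The \'etale algebra $R_k[1/p]$ splits over the domain $\Rbar_\infty[1/p]$. So for each $a\in\Lambda_k$ there is a unique $R_0$-homomorphism $s_a:R_k\to\Rbar_\infty$ such that $s_a(t_k)$ takes the value $a$ at the origin. For $g\in\Gcal$, let $a_j(g)\in\Dcal$ be the value of $g(t_j)$ at the origin. Shifting indices, we see that $a_j(g)$ determines the restriction of $g$ to $R_j$, and that $g\mapsto(a_j(g))_j$ is a bijection
\begin{equation}
\label{eqn:orbits}
  \Gcal\longrightarrow
  \bigl\{(a_j)_{j\in\ZZ}: f(a_{j+1})=a_j,\ \text{$a_j=0$ for $j\ll0$}\bigr\}.
\end{equation}

Conjugation by the shift $t_j\mapsto t_{j+1}$ gives an automorphism $f_*$ of $\Gcal$ with $a_j(f_*g)=f(a_j(g))$ and $f_*G_j=G_{j+1}$. A commuting invertible germ $u$ gives the automorphism $u_*g=U^{-1}gU$, with $a_j(u_*g)=u(a_j(g))$. The group $\Gal(\Kbar/K)$ also acts on $\Gcal$ by conjugation, compatibly with~\eqref{eqn:orbits}.

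\begin{lemma}
\label{lemma:torsor}
Let $f$ and $u$ be as in Theorem~$\ref{thm:main}$. For each $r\in R_k$, the function $a\mapsto s_a(r)$ on $\Lambda_k$ lies in $R_\infty\otimes_\Ocal A_k$. In particular, $G_0$ acts trivially on $\Rbar_\infty/\gn\Rbar_\infty$.
\end{lemma}
\begin{proof}
The function is $\Gal(\Kbar/K)$-equivariant, so it suffices to prove the first assertion after enlarging $K$. We may then assume that every $s_a$ maps $R_k$ into $R_c$. The map $r'\otimes r\mapsto(r's_a(r))_a$ identifies the free $R_c$-module $R_c\otimes_{R_0}R_k$ with a submodule $M\subset R_c^{\Lambda_k}$, and the two modules agree after inverting $p$. Conjugation by $U$ permutes the $s_a$, so a power of $U$ commutes with all of them and preserves $M$. Lemma~\ref{lemma:lattice} gives $M=R_c\otimes A$, and evaluation at the origin shows that $A=A_k$. The last assertion holds because every element of $A_k$ is constant modulo $\gn$.
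\end{proof}

Let $Z$ be the center of $\Gcal$, and put $\Sigma=a_0(Z)$. Since $Z$ is stable under $f_*$, we have $a_j(Z)=\Sigma$ for all $j$.

\begin{lemma}
\label{lemma:center}
Let $f$ be admissible, with no critical points and with Galois tower, and suppose that $G_0$ acts trivially on $\Rbar_\infty/\gn\Rbar_\infty$.
\begin{enumerate}
\item The group $\Gcal$ is nilpotent. The set $\Sigma$ is infinite and stable under $\Gal(\Kbar/K)$, and $f(\Sigma)=\Sigma$.
\item For $z\in Z$ we have $z(t_j)=\tau_b(t_j)$, where $\tau_b\in(R\otimes\Obar)^n$ depends only on $b=a_j(z)$. The $\tau_b$ form an abelian group under composition, with $\tau_b(0)=b$ and $f\circ\tau_b=\tau_{f(b)}\circ f$. If $u$ is an invertible germ commuting with $f$, then also $u\circ\tau_b=\tau_{u(b)}\circ u$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose that a finite continuous quotient $G_0/N$ has an element $g$ of prime order $\ell\ne p$. Then there are a nonzero $r\in\Rbar_\infty^N$ and a primitive $\ell$'th root of unity $\zeta$ with $g(r)=\zeta r$. We may scale $r$ to be nonzero modulo $\gn$. Then $\zeta\equiv1\pmod\gn$, which is false. So $G_0$ is pro-$p$, and Theorem~\ref{thm:GW} applies with $\alpha=f_*$. In particular $Z\ne1$, so $\Sigma\ne\{0\}$. The center is stable under all automorphisms, which gives the stability assertions. Since $f(\Sigma)=\Sigma$ and every point of $\Sigma$ is a root of an iterate, $\Sigma$ is infinite.

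(b) The element $z$ commutes with $G_j$, so it preserves $\Rbar_j$. Its restriction to $\Rbar_j$ is determined by $a_j(z)$, and the shift identifies the different levels $j$. The displayed relations restate the definitions of $f_*$ and $u_*$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}}
\label{section:main}

\begin{proof}[Proof of Theorem~$\ref{thm:main}$]
We already know that the tower is Galois and that Lemma~\ref{lemma:center} applies. Write $X=\Spf R$.

\Step{1}{The closure of $\Sigma$ is a formal group acting on $X$}
The law $(b,b')\mapsto\tau_b(b')$ makes $\Sigma$ an abelian group, and $\Sigma_k=\Sigma\cap\Lambda_k$ is the kernel of its endomorphism $f^k$. Let $\gb_k\subset R$ be the ideal of series vanishing on $\Sigma_k$, and put
\[
  B_k=R/\gb_k,\qquad \gb=\bigcap\gb_k,\qquad B=R/\gb.
\]
These rings are flat over $\Ocal$. Since $R$ is compact, $B=\varprojlim B_k$, and for each $s$ we have $\gb_k\subset\gb+\gm^s$ when $k$ is large.

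Let $r\in R=R_0$. We apply Lemma~\ref{lemma:torsor} to the extension $R_{-k}\subset R_0$ and restrict from $\Lambda_k$ to $\Sigma_k$. This shows that the function $b\mapsto r\circ\tau_b$ lies in $R_\infty\otimes B_k$. Its values lie in $\Rbar_0$, so its coordinates in an $\Ocal$-basis of $B_k$ lie in $R_\infty\cap\Rbar_0[1/p]=R_0$. We obtain homomorphisms $R\to R\otimes B_k$. In the limit they define a morphism
\[
  X\times S\longrightarrow X,\qquad S:=\Spf B,
\]
whose restriction to $X\times\{b\}$ is $\tau_b$ for every $b\in\Sigma$.

By construction, a function on $X\times S$ or on a power of $S$ vanishes if it vanishes whenever the $S$-coordinates lie in $\Sigma$. This remains true after enlarging $K$. It follows that the morphism restricts to a commutative and associative law on $S$ and on each $H_k:=\Spec B_k$. Inversion on $H_k$ is multiplication by $\#\Sigma_k-1$, so it too is a morphism. Thus $S$ is a flat formal group, not necessarily smooth, with finite flat subgroups $H_k$. It acts on $X$, and the orbit map of the origin is the inclusion $S\subset X$. We write $\tau_b$ for the action of any $b\in S(\Obar)$. The germs $f$ and $u$ restrict to endomorphisms of $S$, and the relations of Lemma~\ref{lemma:center}(b) hold for all such $b$.

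\Step{2}{An element $z\in\Gcal$ is central if and only if all $a_j(z)$ lie in $S(\Obar)$}
One direction is clear. Conversely, suppose that all $a_j=a_j(z)$ lie in $S(\Obar)$. The rule $t_j\mapsto\tau_{a_j}(t_j)$ defines an element of $\Gcal$, and by~\eqref{eqn:orbits} this element is $z$. Given $g\in\Gcal$ and $j$, write $g(t_j)=\gamma(t_i)$ with $i\ge j$. The identity
\[
  \gamma\circ\tau_b=\tau_{f^{i-j}(b)}\circ\gamma
\]
holds for $b\in\Sigma$, because $g$ commutes with $Z$. So it holds for all $b\in S(\Obar)$. Taking $b=a_i$ gives $zg(t_j)=gz(t_j)$.

\Step{3}{An isogeny makes $S$ smooth}
The homomorphism $R\otimes R\to R\otimes B_k$ given by the action is surjective by Nakayama's lemma, so $H_k$ acts freely on $X$. By the theorem on quotients by free actions of finite flat group schemes \cite[Theorem~3.4]{Tate97}, there are finite flat $H_k$-torsors
\[
  q:X\longrightarrow X'=\Spf R'\quad\text{and}\quad S\longrightarrow S'=\Spf B',
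\]
where $R'$ and $B'$ are the rings of invariants. Moreover $S'$ is closed in $X'$, with $q^{-1}(S')=S$, and the group $S'$ acts on $X'$. The ring $R'$ contains $(f^k)^*R$, so it is complete, local and noetherian. The ring $R'/\pi$ is regular by flat descent from $R/\pi$. Hence $R'$ is a power series ring over $\Ocal$ in $n$ variables.

Choose $e$ so that $p^e$'th powers kill the nilradical of $B/\pi$. For large $k$, the inclusion $\gb_k\subset\gb+\gm^s$ shows that the special fiber of $H_k$ contains the kernel of the $e$'th power of Frobenius on the special fiber of $S$. We fix such a $k$. The invariants of that kernel in $B/\pi$ are the $p^e$'th powers, so $B'/\pi$ is reduced. A reduced noetherian formal group over a perfect field is smooth. (See \cite[Chapter~II]{Demazure} for both facts.) Thus $S'$ is a smooth formal group over $\Ocal$. Its dimension is positive because $\Sigma$ is infinite.

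The germs $f$ and $u$ preserve $H_k$, so they descend to commuting germs $f_{X'}$ and $u_{X'}$ on $X'$. There is an equivariant finite map $q':X'\to X$ with $q'\circ q=f^k$ and $q\circ q'=f_{X'}^k$. The first relation shows that $q$ and $q'$ have no critical points. Hence $f_{X'}$ is finite without critical points, and $Du_{X'}(0)$ is conjugate over $K$ to $Du(0)$. Also $f_{X'}^{k+\nu}=q\circ f^\nu\circ q'$, so $f_{X'}$ satisfies (A3).

Let $\alpha,\beta\in\End(S')$ be the restrictions of $f_{X'}$ and $u_{X'}$. The derivative at the origin embeds $\End(S')$ in a matrix ring over $\Ocal$. So $\ZZ_p[\alpha]$ is a finite $\ZZ_p$-algebra in which $\alpha$ is topologically nilpotent, and some power of $\alpha$ is a multiple of $p$. Since $\alpha$ is finite, so is $[p]$. Thus $S'$ is $p$-divisible.

Let $T$ be the Tate module of $S'$, and let $V=T\otimes\QQ_p$. Then $\alpha$ is a contracting automorphism of $V$, and the roots of its iterates in $S'(\Obar)$ form the group $V/T$. The map $q$ induces a bijection on backward orbits, since its compositions with $q'$ are shifts. So Step~2 gives an isomorphism of topological groups
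\begin{equation}
\label{eqn:center}
  Z\cong\varprojlim(V/T,\alpha)\cong V,
\end{equation}
under which $f_*$ and $u_*$ act as $\alpha$ and $\beta$.

\Step{4}{The quotient by $S'$}
Choose a smooth formal subscheme $X''\subset X'$ through the origin that is transverse to $S'$ and has complementary dimension. The action map $X''\times S'\to X'$ is an isomorphism on tangent spaces, so it is an isomorphism. In the resulting coordinates $(y,w)$, equivariance gives
\begin{equation}
\label{eqn:skew}
\begin{aligned}
  f_{X'}(y,w)&=\bigl(f_{X''}(y),\;\alpha(w)+_{S'}P(y)\bigr),\\
  u_{X'}(y,w)&=\bigl(u_{X''}(y),\;\beta(w)+_{S'}Q(y)\bigr).
\end{aligned}
\end{equation}
Modulo $\pi$, the components of $f_{X''}$ are part of a regular sequence in $\FF\ps{y,w}$, so $f_{X''}$ is finite. The Jacobian matrices in~\eqref{eqn:skew} are block triangular. Hence the pair $(f_{X''},u_{X''})$ satisfies the hypotheses of the theorem in fewer than $n$ variables. We mark the objects attached to it with a double prime.

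We claim that $\Gcal''=\Gcal/Z$. A function on $X$ that is invariant under all $\tau_b$ with $b\in\Sigma$ is invariant under $S$, so it is a function of $y$. Thus $\Rbar''_j=\Rbar_j^Z$ for all $j\le\infty$, and restriction gives a homomorphism $\Gcal\to\Gcal''$ that is trivial on $Z$. The image of $G_j$ is a closed subgroup of $G_j''$ with fixed ring $\Rbar''_j$, so it equals $G''_j$. If $g$ lies in the kernel, then every $a_j(g)$ maps to the origin of $X''$ and hence lies in $q^{-1}(S')=S$. By Step~2, $g\in Z$. This proves the claim.

\Step{5}{Induction on $n$}
For (a), the inductive hypothesis gives a commuting triangular pair with a finite unramified equivariant map $h''$ to $X''$. We append one block to this pair, given by the second components of~\eqref{eqn:skew} with $P\circ h''$ and $Q\circ h''$ in place of $P$ and $Q$. The new pair is triangular. It commutes because its commutation relation in the last block is the pullback of the one for~\eqref{eqn:skew}. We may then take $h=q'\circ(h''\times\mathrm{id})$.

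For (b), Step~4 and~\eqref{eqn:center} show that the quotients of the upper central series of $\Gcal$ are the rational Tate modules of the formal groups in (a). So $G_f$ is a torsion-free nilpotent pro-$p$ group of finite rank. It is therefore a $p$-adic Lie group \cite[Chapter~8]{DDMS}.

For (c), suppose that $G_f$ is abelian. Then so is $\Gcal=\bigcup f_*^{-k}G_0$. Hence $\Sigma_k=\Lambda_k$ and $\gb=\bigcap(f^k)=0$. So $S=X$, and $f$ and $u$ are endomorphisms of a formal group law over $\Ocal$. It is $p$-divisible by the argument used for $S'$ in Step~3. Conversely, if $f$ is an endomorphism of a $p$-divisible formal group, then the translations by $\Lambda_k$ show that each $f^k$ is an abelian cover.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor:main}$]
(a) Let $Z_1\subset Z_2\subset\cdots$ be the upper central series of $\Gcal$, with quotients $V_1,V_2,\ldots$. The endomorphism algebra of a $p$-divisible formal group over $\Ocal$ acts faithfully on both its Lie algebra over $K$ and its rational Tate module. So an endomorphism has the same minimal polynomial over $\QQ_p$ on the two spaces. Hence the eigenvalues of $g_*$ on each $V_i$ are $\QQ_p$-conjugates of eigenvalues of $Dg(0)$.

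Suppose that $\Gcal$ is not abelian, and take $i$ minimal with $[Z_2,Z_i]\ne1$. The commutator induces a nonzero continuous bi-additive map $V_2\times V_i\to V_1$. This map is $\QQ_p$-bilinear and $g_*$-equivariant, so it produces a relation $\lambda\lambda'=\lambda''$. In the absence of such a relation, Theorem~\ref{thm:main}(c) applies. The last sentence of (a) follows because the eigenvalues of $Df(0)$ satisfy $0<|\lambda|<1$.

(b) Apply (a) to $f=[p]$ and $u=[1+p]$. The logarithms of the given law and of the resulting integral law are both tangent to the identity, and both satisfy $L\circ f=pL$. These conditions determine $L$, so the laws coincide.

(c) The backward orbits of $a$ form a $G_f$-torsor, and $\Gal(\Kbar/K(a))$ acts compatibly on the torsor and on $G_f$. So the Galois group in question is a quotient of a closed subgroup of $G_f\rtimes\Aut(G_f)$. This is a $p$-adic Lie group by \cite[Theorem~5.7]{DDMS}.
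\end{proof}

\section{Proof of Theorem~\ref{thm:example}}
\label{section:example}

\begin{proof}[Proof of Theorem~$\ref{thm:example}$]
The element $\Psi_m\in\Frac\Ocal\ps{x}$ has no zeros or poles in the open unit disk and takes the value $1$ at the origin. So $\Psi_m\in1+x\Ocal\ps{x}$. Comparing divisors and leading terms gives $\psi_{m\ell}=(\psi_m\circ[\ell])\psi_\ell^{m^2}$. Hence $\Psi_{m\ell}=(\Psi_m\circ[\ell])\Psi_\ell^{m^2}$, which says that $F_m\circ F_\ell=F_{m\ell}$. The pair $(F_p,F_{1+p})$ is triangular for the groups $\hat E$ and $\hat{\mathbb G}_m$, so $F_p$ is admissible. The eigenvalues of $DF_{1+p}(0)$ are $1+p$ and $(1+p)^2$.

Now let $E$ be supersingular, so that $E[p]=\hat E[p]$, and suppose that $F_p$ is an endomorphism of an integral formal group law. Let $P\in E[p]$ be nonzero, and choose a root $(P,z_0)$ of $F_p$. Translation by this root is a map $(\tau_1,\tau_2)$ that sends the origin to $(P,z_0)$ and satisfies $F_p\circ(\tau_1,\tau_2)=F_p$. The first coordinate of this equation gives $\tau_1=x\oplus P$, where $\oplus$ is the law on $\hat E$. The second coordinate, at $z=0$, gives
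\[
  \bigl(1+\tau_2(x,0)\bigr)^{p^2}
  =\frac{\Psi_p(x)}{\Psi_p(x\oplus P)}
  =\frac{\psi_p(x)}{\psi_p(x\oplus P)}\Bigl(\frac{x}{x\oplus P}\Bigr)^{p^2}.
\]

The function $\psi_p(x)/\psi_p(x\oplus P)$ on $E$ has divisor $p^2(-P)-p^2(O)$. So it equals $\varphi^p$ for a function $\varphi$ with divisor $p(-P)-p(O)$. The displayed formula shows that $\varphi=w^p$ for some $w\in\Frac(\Ocal\ps{x}\otimes\Obar)$.

On the other hand, $\varphi\circ[p]=g^p$ for a function $g$ on $E$, and the Weil pairing is given by $e_p(Q,-P)=g(x\oplus Q)/g(x)$ \cite[III.8]{AEC}. The expansion of $g$ on $\hat E$ is a constant multiple of $w\circ[p]$, so it is invariant under translation by $\hat E[p]=E[p]$. This contradicts the nondegeneracy of the Weil pairing.
\end{proof}

\section{Proof of Theorem~\ref{thm:galois}}
\label{section:galois}

Let $f$ be as in Theorem~\ref{thm:galois}. Choose $\pi_0=\pi$ and $\pi_j\in\Dcal$ with $f(\pi_{j+1})=\pi_j$, and put $K_j=K(\pi_j)$ and $K_\infty=\bigcup K_j$. Each extension $K_{j+1}/K_j$ is totally ramified of degree $m$, and $\pi_{j+1}$ is a uniformizer. We normalize the valuation $v$ on $\Kbar$ by $v(\pi)=1$. We first record a uniform version of a standard ramification estimate.

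\begin{lemma}
\label{lemma:ramification}
For every $D$ there is a $c$ with the following property. If $N/K_k$ is Galois of degree at most $D$, for any $k$, then $NK_j$ and $K_\infty$ are linearly disjoint over $K_j$ for all $j\ge k+c$. Moreover, the valuation of the different of $NK_j/K_j$ tends to $0$ as $j\to\infty$.
\end{lemma}
\begin{proof}
We use the upper numbering on $\Delta_j=\Gal(\Kbar/K_j)$ and the Herbrand function $\psi_j$ of $K_{j+1}/K_j$; see \cite[\S1]{Wintenberger} for the non-Galois case. Thus $\Delta_j^y\cap\Delta_{j+1}=\Delta_{j+1}^{\psi_j(y)}$.

Every conjugate $\pi'$ of $\pi_{j+1}$ over $K_j$ satisfies $(\pi'-\pi_{j+1})^m\equiv0\pmod\pi$. So the difference $\pi'-\pi_{j+1}$ has valuation at least $m^j$ in the normalization of $K_{j+1}$. Hence $\psi_j(y)=y$ for $y+1\le m^j$. All slopes of $\psi_j$ are at most $m$.

Let $y_j\ge-1$ be the last upper break of $NK_j/K_j$, and put $w_j=(y_j+1)/m^j$. Then $y_{j+1}\le\psi_j(y_j)$, so
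\[
  w_{j+1}\le
  \begin{cases}
    w_j/m&\text{if $w_j\le1$,}\\
    w_j-1+1/m&\text{if $w_j\ge1$.}
  \end{cases}
\]
The breaks of $N/K_k$ are bounded by the absolute ramification index of $N$, so $w_k\le Dv(p)+1$. Hence $w_j\to0$, and $w_j<1$ for $j\ge k+c$, where $c\ge1$ does not depend on $k$ or $N$.

For such $j$, choose $y>0$ with $y_j<y<m^j-1$. Then $\Delta_j^y$ acts trivially on $N$. For every $i>j$, the Herbrand function of $K_i/K_j$ has slope $1$ at $y$, so $\Delta_j^y\Delta_i=\Delta_j$. Thus $NK_j\cap K_\infty=K_j$. Finally, the different of $NK_j/K_j$ has valuation at most $w_j$.
\end{proof}

The next result takes the place of Proposition~\ref{prop:covers}.

\begin{proposition}
\label{prop:small}
Let $f$ be as in Theorem~$\ref{thm:galois}$\textup{(a)} or \textup{(b)}. If the subgroup $H\subset\Gamma$ that fixes $K_\infty$ is topologically finitely generated, then the tower of $f$ is Galois.
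\end{proposition}
\begin{proof}
Fix $r\ge1$, and let $M_k$ be the field generated over $K_k$ by the solutions in $\Dcal$ of $f^r(x)=\pi_k$. It is Galois over $K_k$ of degree at most $(m^r)!$. Since $H$ has only finitely many open subgroups of each index, there is a finite Galois extension $K'/K$ with $M_k\subset K'K_\infty$ for all $k$. We apply Lemma~\ref{lemma:ramification} to $N=K'M_k$. It gives a $c\ge r$, independent of $k$, such that
\[
  [NK_{k+c}:K_{k+c}]=[K'K_\infty:K_\infty]\le[K'K_{k+c}:K_{k+c}].
\]
Hence $M_k\subset K'K_{k+c}$ for all $k$.

By Weierstrass preparation, $R_r\otimes_{R_0}R_c=R_c[y]/(P)$ for a monic polynomial $P$. Write $t=t_c$. We have shown that the specialization of $P$ at $t=\pi_k$ splits over $K'K_k$ for every $k\ge c$.

We use Epp's theorem \cite{Epp}, \cite[Tag~09F9]{Stacks}. It says that an extension of discrete valuation rings acquires ramification index $1$ after a finite extension of the base field, provided that the largest perfect subfield of the upper residue field is separable algebraic over the lower one. That condition holds when the lower residue field is finite and the upper one is a finite extension of $\FF(\!(t)\!)$. So after enlarging $K'$, we may assume that the splitting field $F$ of $P$ over $\Frac\Ocal'\ps{t}$ has ramification index $1$ above $\pi'\Ocal'\ps{t}$. Here $\Ocal'$ is the ring of integers of $K'$ and $\pi'$ is a uniformizer. We claim that the residue field extension is separable.

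Let $\Ocal^\sharp$ be the ultraproduct of the valuation rings of the fields $K'K_k$ along a nonprincipal ultrafilter. Let $\gp\subset\Ocal^\sharp$ be the prime ideal of sequences $(\eta_k)$ with $\lim v(\eta_k)>0$. Since $v(\pi_k)\to0$, evaluation at $(\pi_k)_k$ embeds $\Ocal'\ps{t}$ in $\Ocal^\sharp$, and $\gp$ lies over $\pi'\Ocal'\ps{t}$. The polynomial $P$ splits over $\Ocal^\sharp$. So $F$ embeds in $\Frac\Ocal^\sharp$, and the residue field of a prime of $F$ above $\pi'$ embeds in $\Frac(\Ocal^\sharp/\gp)$.

Suppose that the residue field extension is inseparable. Then it contains a $p$'th root of $t$. So there are integers $y_k,z_k\in K'K_k$ such that
\[
  \eta_k:=\pi_ky_k^p-z_k^p
  \quad\text{satisfies}\quad \lim v(\eta_k)>0,
  \quad\text{while}\quad \lim v(y_k)=0.
\]
Let $\Omega_k$ be the module of differentials over $\Ocal$ of the valuation ring of $K'K_k$. It is cyclic, and its annihilator has valuation at least $v(f'(\pi_1))\ge1$. The element $d\pi_k$ generates $\gd_k\Omega_k$, where $\gd_k$ is the different of $K'K_k/K_k$. If $\varpi_k$ is a uniformizer of $K'K_k$, then $d\eta_k\in(\eta_k/\varpi_k)\Omega_k$ whenever $v(\eta_k)>0$. Differentiating the definition of $\eta_k$ therefore gives
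\[
  y_k^p\,\gd_k\,\Omega_k\subset(p,\eta_k/\varpi_k)\,\Omega_k.
\]
But $v(\varpi_k)\to0$, and $v(\gd_k)\to0$ by Lemma~\ref{lemma:ramification} applied to the Galois closure of $K'$. So this inclusion fails along the ultrafilter, which proves the claim.

Thus $F$ is unramified over $\pi'\Ocal'\ps{t}$. In case (b) it is unramified over all other height one primes, since $f$ has no critical points. In case (a), the series $f'$ is $mx^{m-1}$ times a unit, so only the prime $(t)$ needs attention. Its residue characteristic is $0$, and $R_r$ and $R_c$ have ramification indices $m^r$ and $m^c$ over $R_0$ there. Since $c\ge r$, Abhyankar's lemma shows that $F$ is unramified over $(t)$ as well. By Theorem~\ref{thm:purity}, the polynomial $P$ splits over $\Rbar_c$. As $r$ was arbitrary, the tower is Galois.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:galois}$]
If $\Phi$ is integral in case (a), then the preimages of $\pi$ generate the field obtained by adjoining all $p$-power roots of $\Phi(\pi)$. If $f$ is an endomorphism of an integral formal group in case (b), then $\Gamma$ embeds in the affine group of its Tate module. Either way, $\Gamma$ is a $p$-adic Lie group.

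Closed subgroups of compact $p$-adic Lie groups are topologically finitely generated. By Proposition~\ref{prop:small}, it therefore remains to prove integrality under the assumption that the tower is Galois. We use twice the following fact. If $C\in\Ocal\ps{x}[1/p]$ takes integral values at points $b\in\Dcal$ with $v(b)$ arbitrarily small, then $C\in\Ocal\ps{x}$. Indeed, $v(C(b))$ tends to the least valuation of a coefficient of $C$ as $v(b)\to0$.

(a) The tower is totally ramified over the prime $(t_0)$, which has residue characteristic $0$. So $G_f$ is abelian, and each $f^k$ is a Galois cover. Its $m^k$ automorphisms fix the origin, so they are the series $\Phi^{-1}(\zeta\Phi(x))$ with $\zeta^{m^k}=1$. Hence these series have integral coefficients. Write
\[
  \Phi^{-1}\bigl((1+z)\Phi(x)\bigr)=\sum C_j(z)x^j
  \quad\text{with $C_j\in K[z]$.}
\]
Each $C_j$ is integral at $z=\zeta-1$ for all $p$-power roots of unity $\zeta$, so $C_j\in\Ocal[z]$. When the left-hand side is expanded in powers of $1+z$, the coefficient of the first power is $\Phi(x)$. So $\Phi\in\Ocal\ps{x}$.

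(b) The domain $\Rbar_\infty/\gn\Rbar_\infty$ is purely inseparable over $\Rbar_0/\gn\Rbar_0$, so $G_0$ acts trivially on it and Lemma~\ref{lemma:center} applies. Let $\lambda=f'(0)$. The series $L=\lim f^k/\lambda^k$ converges on $\Dcal$ \cite{Lubin}. Since $f'/\lambda\in1+x\Ocal\ps{x}$, the chain rule shows that $L'$ is a unit of $\Ocal\ps{x}$. With $\partial=(1/L')\,d/dx$, we have
\[
  L^{-1}\bigl(L(x)+L(y)\bigr)
  =\sum_{i\ge0}(\partial^ix)\frac{L(y)^i}{i!}
  =\sum_{j\ge0}C_j(x)y^j,
\]
where $C_j\in\Ocal\ps{x}[1/p]$. For $b\in\Sigma$ we have $L\circ\tau_b=L$ and $\tau_b(0)=b$. Taylor's formula in the local coordinate $L$ at $b$ then gives $\tau_b(y)=\sum C_j(b)y^j$, so every $C_j(b)$ is integral. Since $\Sigma\ne\{0\}$ and $f(\Sigma)=\Sigma$, the set $\Sigma$ contains points of arbitrarily small valuation. Hence $C_j\in\Ocal\ps{x}$ for all $j$.
\end{proof}

\section{Germs outside the scope of the theorems}
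\label{section:questions}

The arguments above leave three problems open. The first concerns hypothesis (A3), which is automatic for $n=1$. We used it in Lemma~\ref{lemma:fixed} and to obtain a perfect residue field in Proposition~\ref{prop:covers}.

\begin{question}
Does Theorem~\ref{thm:main} remain true for $n\ge2$ if (A3) is weakened to the condition that all eigenvalues of $Df(0)$ lie in $\gn$?
\end{question}

Without (A2) the tower need not be Galois, as the Chebyshev polynomials show.

\begin{question}
Suppose that (A2) is weakened to $\det Df(0)\ne0$. Does Theorem~\ref{thm:main}(a) hold with a finite germ $h$ that may have critical points?
\end{question}

Finally, the proof of Proposition~\ref{prop:small} depends on $\pi_k$ being a uniformizer of $K_k$, and this has no analogue in several variables.

\begin{question}
Let $f$ be an admissible germ in $n\ge2$ variables without critical points. If the roots of its iterates generate a $p$-adic Lie extension of $K$, must its tower be Galois?
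\end{question}

\end{document}
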